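# Smoothing by fractal averages and the unbalanced Elekes–Rónyai problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a real analytic function that is not locally of the form $h(a(x)+b(y))$. We prove that $\dim f(A\times B)\ge\min\{1,\dim A+\varepsilon\}$ for all Borel sets of positive dimension, where $\varepsilon>0$ depends only on $\dim B$, however small that is. This follows from a theorem valid in $\mathbb R^d$, which characterises the smooth one-parameter families of local diffeomorphisms whose averages against Frostman measures are uniformly smoothing. The criterion is that Hörmander's condition holds using only brackets of length at least two.

## 1. Introduction

### The problem and previous results

Let $f$ be real analytic on a connected open set $\Omega\subset\mathbb R^2$. Call $f$ *special* if on some nonempty open set it equals $h(a(x)+b(y))$, with $h,a,b$ analytic. Special functions need not increase Hausdorff dimension, because $\mathbb R$ has Borel subgroups of every dimension [EV]. Following Elekes and Rónyai [ER], one expects all other functions to expand.

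For nonspecial $f$ and $1>\alpha=\dim A\ge\beta=\dim B>0$, the following is known.

- Raz and Zahl [RZ] proved $\dim f(A\times B)\ge\beta+c(\beta)$ with $c(\beta)>0$.
- M.-Q. Pham [Ph] proved $\dim f(A\times B)\ge\min\{1,\alpha+\beta-2/3\}$.
- Li, Pham, Pham and Shen [LPPS] gave explicit bounds in terms of $\beta$, such as $4\beta/3$ for $\beta\le2/3$. They obtain positive measure when $\alpha+\beta>3/2$, and ask which dimension thresholds guarantee it.
- For $f=x(x+y)$ and $\alpha\le2/3$, Demeter and O'Regan [DO] proved the lower bound $2(\alpha+\beta)/3$.

None of these gives any gain over $\dim A$ when $\beta\le\alpha/2$. The *unbalanced problem* is whether there is a gain for every $\beta>0$. For polynomials and finite sets, Bays and Zou [BZ] passed the corresponding barrier by model theory. We solve the problem for Hausdorff dimension.

### New results

**Theorem 1.** For every $\beta\in(0,1]$ there is $\varepsilon=\varepsilon(\beta)>0$ with the following property. Let $f$ be nonspecial, and let $A,B$ be Borel sets with $A\times B\subset\Omega$, $\dim A>0$ and $\dim B\ge\beta$. Then
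$$\dim f(A\times B)\ge\min\{1,\dim A+\varepsilon\}.$$
If $\dim A>1-\varepsilon$, then $f(A\times B)$ has positive Lebesgue measure.

The gain is independent of both $f$ and $\dim A$. It is not explicit, and we do not improve the explicit bounds above in the balanced range.

Theorem 1 comes from a smoothing estimate. A measure $\nu$ on $\mathbb R$ is *$(\beta,K)$-Frostman* if $\nu(I)\le K|I|^\beta$ for all intervals $I$. Let $\gamma(x,y)=\gamma_y(x)$ be a smooth map from an open subset of $\mathbb R^d\times\mathbb R$ to $\mathbb R^d$, with $D_x\gamma$ invertible. For a smooth cutoff $\psi$ with compact support in that set, put
$$T_\nu h(x)=\int h(\gamma(x,y))\,\psi(x,y)\,d\nu(y).$$
Consider the vector fields $X_y=(D_x\gamma)^{-1}\partial_y\gamma$. For fixed $y$, let $\mathfrak g_y$ be the Lie algebra over $\mathbb R$ generated by the fields $\partial_y^jX_y$, $j\ge0$. Our condition at a point $(x,y)$ is
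$$\{Z(x):Z\in[\mathfrak g_y,\mathfrak g_y]\}=\mathbb R^d.\tag{H}$$

**Theorem 2.**

(a) Suppose (H) holds on $\operatorname{supp}\psi$. For every $\beta\in(0,1]$ there is $\varepsilon>0$ such that, for every $\sigma\in\mathbb R$, the operators $T_\nu:H^\sigma\to H^{\sigma+\varepsilon}$ are bounded uniformly over all $(\beta,1)$-Frostman measures $\nu$.

(b) Suppose that, for some $\varepsilon>0$, the operators $T_\nu:L^2\to H^\varepsilon$ are bounded uniformly over the measures $\nu=a(y)\,dy$ with $0\le a\le1$. Then (H) holds wherever $\psi\ne0$.

For Lebesgue measure $\nu$, Christ, Nagel, Stein and Wainger [CNSW] showed that smoothing is governed by the spanning of $\mathfrak g_y$ itself. Theorem 2 is the counterpart for fractal measures. For $d=1$, Christ [Ch] proved related estimates with rough densities. Related growth and spectral gap theorems are known in simple and perfect Lie groups [BG, BIS, HS]. Here $\mathfrak g_y$ may be solvable or infinite-dimensional.

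**Corollary 3.** Let $(\gamma_y)$ be a smooth family of diffeomorphisms of a closed manifold, satisfying (H) everywhere. Let $y_1,y_2,\dots$ be independent with a common compactly supported Frostman law of any positive exponent. For every $k$, the law of $\gamma_{y_n}\circ\dots\circ\gamma_{y_1}(x)$ has a $C^k$ density for all $x$ and all $n\ge n(k)$. Every stationary measure has a $C^\infty$ density.

### Method

The starting point is an idea from Orponen's work on the $ABC$ sum-product problem [Or]. When $B$ is much smaller than $A$, failure of growth gives no small doubling for either set. He therefore builds a long chain of iterated sums and pigeonholes a stage at which the chain stops growing. This turns a weak theorem about whole sumsets into a robust one.

Lemma 5 does this for unitary representations of noncommutative groups. It lets us replace an average over independent parameters by an average over any words of bounded length, including commutators. The chain is built from popular quotients, as in the asymmetric Balog–Szemerédi–Gowers theorem [TV] and Murphy's version for group actions [Mu].

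In a nilpotent group, long commutators produce products of many parameters, and these oscillate by Bourgain's sum-product theory. We pass from diffeomorphisms to nilpotent groups by lifting and transference, in the spirit of [RS, CNSW].

## 2. Tools

We use two results from additive combinatorics.

**(BSG)** (Tao [Ta, Theorem 5.4].) Let $A$ be a finite nonempty subset of a group and $K\ge2$. Suppose $a^{-1}b=a'^{-1}b'$ has at least $|A|^3/K$ solutions in $A^4$. Then there are a finite symmetric set $\Gamma\ni1$ and a group element $x$ with
$$|\Gamma|\le K^C|A|,\qquad|A\cap x\Gamma|\ge K^{-C}|A|,\qquad|\Gamma^n|\le K^{Cn}|\Gamma|\quad(n\ge1).$$
Here $C$ is absolute.

**(SP)** (Bourgain [Bo], in the form of Orponen, de Saxcé and Shmerkin [OSS].) If $\beta\in(0,1]$ and $n\beta>1$, there is $\tau>0$ such that independent random variables $t_1,\dots,t_n\in[-1,1]$ with $(\beta,3)$-Frostman laws satisfy
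$$|\mathbb E\,e^{i\xi t_1\cdots t_n}|\le C(n,\beta)|\xi|^{-\tau}.$$

Below, implicit constants never depend on the measures, the representations, or the scales $Q,\Lambda,\delta,\lambda$. The norm of a polynomial or multilinear form is the largest absolute value of its coefficients.

**Lemma 4.** Let $r_0\in2^{-\mathbb N}$, and let $\nu$ be $(\beta,1/r_0)$-Frostman on $[0,1)$. There are finitely many disjoint Borel sets $E_j$, covering all but mass $r_0$, with the following properties. Each $E_j$ lies in a dyadic interval $I_j$ with $r_0^{6/\beta}\le|I_j|\le r_0$. The normalised restriction of $\nu$ to $E_j$ becomes $(\beta/2,3)$-Frostman when $I_j$ is rescaled to $[0,1)$.

*Proof.* Call a dyadic interval $I$ *heavy* if $|I|\le r_0$ and $\nu(I)\ge r_0^2|I|^{\beta/2}$. The Frostman bound forces $|I|\ge r_0^{6/\beta}$.

Choose a shortest heavy interval $I$. Every dyadic $I'\subset I$ satisfies $\nu(I')\le(|I'|/|I|)^{\beta/2}\nu(I)$, which gives the required Frostman bound. Remove this piece and repeat with the remaining measure.

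The removed masses are bounded below, so the process stops. At that point each of the $1/r_0$ dyadic intervals of length $r_0$ has mass less than $r_0^2$. ∎

## 3. Saturation

**Lemma 5.** Fix integers $D,L\ge1$, a number $\eta>0$, and constants $(C_n)$. There is $\varepsilon\in(0,1/2)$ such that the following holds for large $Q$.

Let $\mu$ be a probability measure on a group, with finite support $S$ satisfying $|(S^{-1}S)^n|\le C_nQ^D$ for all $n$. Let $\pi$ be a unitary representation and $v,v'$ unit vectors with
$$\sum_a\mu(a)|\langle\pi(a)v,v'\rangle|\ge Q^{-\varepsilon}.$$
Then there is $S'\subset S$ with $\mu(S')\ge Q^{-\eta}$ such that
$$\mathbb E\,|\langle\pi(g)v,\pi(g')v\rangle|^2\ge Q^{-\eta}\tag{1}$$
whenever $g,g'$ are independent and identically distributed in $(S'^{-1}S')^L$.

*Proof.* Fix a large integer $J$. Write $X\succeq Y$ for $X\ge Q^{-O_J(\varepsilon)}Y$. For large $Q$ this absorbs constants and powers of $\log Q$.

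*The chain.* The elements with $|\langle\pi(a)v,v'\rangle|\ge Q^{-\varepsilon}/2$ have mass at least $Q^{-\varepsilon}/2$. Discard those with $\mu(a)<Q^{-\varepsilon}/(4|S|)$, and sort the rest by the dyadic size of $\mu(a)$. This gives a set $A_0$ with $\mu(A_0)\succeq1$ on which $\mu$ is constant up to a factor $2$.

Put $v_0=v'$ and $v_j=v$ for $j\ge1$. We construct sets $A_{j+1}\subset A_j^{-1}A_j$, for $j<J$, so that
$$|\langle\pi(g)v,v_j\rangle|\succeq1\qquad(g\in A_j),\tag{2}$$
$$r_j(g):=\#\{(a,b)\in A_j^2:a^{-1}b=g\}\succeq\frac{|A_j|^2}{|A_{j+1}|}\qquad(g\in A_{j+1}).\tag{3}$$

Suppose (2) holds for $A_j$. Then there are unimodular numbers $c_a$ such that the average of $c_a\pi(a)v$ over $A_j$ has norm $\succeq1$. Squaring, we find that a proportion $\succeq1$ of the pairs $(a,b)$ satisfy $|\langle\pi(a^{-1}b)v,v\rangle|\succeq1$. Sort their quotients by the dyadic size of $r_j$, and let $A_{j+1}$ be the class accounting for the most pairs. This gives (3), and (2) for $j+1$.

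*Stabilisation.* For large $Q$ we have $1\le|A_j|\le Q^{2D}$ for all $j\le J$. Hence some $j<J$ has $|A_{j+1}|\le Q^{2D/J}|A_j|$. By (3),
$$\sum_gr_j(g)^2\ge|A_j|^3/K,\qquad K=Q^{2D/J+O_J(\varepsilon)}.$$
Apply (BSG) to this $A_j$, obtaining $\Gamma$ and $x$.

*Return to $S$.* Let $p_i=\max_z|A_i\cap z\Gamma|/|A_i|$. For every $z$,
$$\sum_{g\in A_{i+1}\cap z\Gamma}r_i(g)\le\sum_{a\in A_i}|A_i\cap az\Gamma|\le p_i|A_i|^2.$$
So (3) gives $p_i\succeq p_{i+1}$, and therefore $p_0\succeq K^{-C}$. Thus some $S'=A_0\cap z\Gamma$ has $\mu(S')\succeq K^{-C}$. Note that $S'^{-1}S'\subset\Gamma^2$.

*Proof of (1).* Put $w=\pi(x^{-1})v_j$. For $g\in\Gamma^{2L}$ we have $g\Gamma\subset\Gamma^{2L+1}$, so by symmetry of $\Gamma$ and (2),
$$\sum_{q\in\Gamma^{2L+1}}|\langle\pi(g)v,\pi(q)w\rangle|^2\ge\sum_{q\in\Gamma}|\langle\pi(xq)v,v_j\rangle|^2\succeq K^{-C}|A_j|.$$
Let $\Pi_v$ denote the orthogonal projection onto $\mathbb Cv$, and let $R$ be the average of $\Pi_{\pi(q)w}$ over $q\in\Gamma^{2L+1}$. Then $\|R\|_{HS}\le1$ and
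$$\langle\Pi_{\pi(g)v},R\rangle_{HS}\succeq K^{-C(2L+3)}.$$
Hence $\|\mathbb E\,\Pi_{\pi(g)v}\|_{HS}\succeq K^{-C(2L+3)}$. The square of this norm is the left side of (1). To finish, choose $J$ large in terms of $D,L,\eta$, and then $\varepsilon$ small. ∎

## 4. Oscillation from commutators

The next two lemmas will produce random words that violate (1).

**Lemma 6.** Let $a,b$ be independent random unitary operators, each taking finitely many values. Suppose that the values of $b$ commute with one another, and that $ba=e^{i\theta(a,b)}ab$ with $\theta$ real. Let $(a',b')$ be an independent copy of $(a,b)$. For every unit vector $v$,
$$\mathbb E\,|\langle bav,b'a'v\rangle|^2\le\mathbb E_{b,b'}\big|\mathbb E_a\,e^{i\theta(a,b)-i\theta(a,b')}\big|.$$

*Proof.* Put $M=\mathbb E\,(b\otimes b^{-1})$. Since $b$ and $b'$ commute, $\langle b^{-1}q,b'^{-1}p\rangle=\langle b'q,bp\rangle$ for all vectors $p,q$. Hence
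$$\mathbb E_{b,b'}|\langle bp,b'q\rangle|^2=\langle M(p\otimes q),M(q\otimes p)\rangle.$$
By Cauchy–Schwarz and symmetry, the left side in the lemma is at most $\mathbb E\|M(av\otimes a'v)\|^2$. Now
$$M(av\otimes a'v)=(a\otimes1)\,\mathbb E_b\big[e^{i\theta(a,b)}\,bv\otimes b^{-1}a'v\big].$$
Drop the unitary $a\otimes1$, expand the squared norm, and average over $a$ first. ∎

Write $P(y)=(y,y^2,\dots,y^N)$. It is essential that $s_0$ in the next lemma does not depend on $N$.

**Lemma 7.** For every $\beta\in(0,1]$ there is $s_0=s_0(\beta)\ge3$ with the following property. Given $s\ge s_0$ and $N\ge2$, there is $\eta\in(0,1)$ such that the following holds for large $\Lambda$.

Let $\Phi$ be a real $s$-linear form on $\mathbb R^N$ of norm $\Lambda$. Let $\mu$ be a $(\beta,\Lambda^\eta)$-Frostman probability measure on a Borel set $E\subset[0,1)$. Then there are points $z_1,\dots,z_s\in E$ and independent $E$-valued random variables $y_1,\dots,y_s$ such that the vectors $V_i=P(y_i)-P(z_i)$ satisfy
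$$\mathbb E\,\Big|\mathbb E_{V_1}\,e^{i\Phi(V_1,V_2,\dots,V_s)-i\Phi(V_1,V_2',\dots,V_s')}\Big|\le\Lambda^{-\eta}.\tag{4}$$
Primes denote independent copies.

*Proof.* Fix an integer $k$ with $(k-1)\beta/2>1$, and put $c=\beta/(13k)$. Choose $s_0>k$ with $(1-\beta/3)^{s_0-k}\le c/2$. We take $\eta\le c$ small in terms of $\beta,s,N$.

If $p\ne0$ is a polynomial of degree at most $N$, factorisation shows that $\{y\in[0,1]:|p(y)|<t\|p\|\}$ is covered by $N$ intervals of length $O(t^{1/N})$. So there is $C=C(N,\beta)$ such that, for large $\Lambda$,
$$\mu\{|p|<\Lambda^{-C\eta}\|p\|\}\le\Lambda^{-2\eta}.\tag{5}$$

*Step 1: choose a scale.* Apply Lemma 4 with $\Lambda^{-c}/2<r_0\le\Lambda^{-c}$, and pigeonhole the lengths of the intervals. We obtain
$$\Lambda^{-1/(2k)}\le\rho\le\Lambda^{-c}$$
such that the pieces with $|I_j|=\rho$ have a union $E'\subset E$ of mass at least $\Lambda^{-\eta}$. Then $\|\Phi\|=\rho^{-k}\Lambda^x$ for some $x\in[1/2,1]$.

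*Step 2: freeze all but $k$ variables.* Suppose $\Psi$ is a multilinear form of norm $\rho^{-k}\Lambda^x$, where $3^{-s}\le x\le1$. We claim that its last variable can be set equal to $P(y)-P(z)$, with $y,z\in E$, so that the new norm is $\rho^{-k}\Lambda^{x'}$ with
$$x/3\le x'\le(1-\beta/3)x.$$

Insert basis vectors in the other variables to get a polynomial $p(y)=\Psi(\dots,P(y))$ with $\|p'\|\gtrsim\|\Psi\|$. By (5), the set where $|p'|\ge\Lambda^{-C\eta}\|p'\|$ has mass at least $1/2$. It is a union of $O(1)$ intervals. So it contains an interval of length at most $t=\Lambda^{-\beta x/2}$ and mass $\gtrsim t$.

By the Frostman bound, this interval contains $y,z\in E$ with $|y-z|\gtrsim\Lambda^{-x/2-\eta/\beta}$. By the mean value theorem, the new norm lies between $\Lambda^{-x/2-O(\eta)}\|\Psi\|$ and $O(t)\|\Psi\|$. This proves the claim.

Apply the claim $s-k$ times. This fixes deterministic vectors $V_{k+1},\dots,V_s$ and leaves a $k$-linear form $\Psi$ with
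$$\|\Psi\|=\rho^{-k}\Lambda^x,\qquad3^{-s}\le x\le c/2.$$

*Step 3: linearise.* The polynomial $\Psi(P'(z_1),\dots,P'(z_k))$ has norm comparable to $\|\Psi\|$. Since $\mu(E')>\Lambda^{-2\eta}$, we can apply (5) one variable at a time to find $z_1,\dots,z_k\in E'$ such that
$$\xi:=\rho^k\,\Psi(P'(z_1),\dots,P'(z_k))\quad\text{satisfies}\quad|\xi|\ge\Lambda^{x-O(\eta)}\ge\Lambda^{3^{-s}/2}.$$

For $i\le k$, draw $y_i$ from $\mu$ conditioned on the piece containing $z_i$. Then $t_i=(y_i-z_i)/\rho\in[-1,1]$ has a $(\beta/2,3)$-Frostman law, and $V_i=\rho t_iP'(z_i)+O(\rho^2)$. Since $\Lambda^x\rho\le\Lambda^{-c/2}$,
$$\Phi(V_1,\dots,V_s)=\xi t_1\cdots t_k+O(\Lambda^{-c/2}).$$
By Cauchy–Schwarz, the left side of (4) is at most
$$O(\Lambda^{-c/2})+\Big(\mathbb E_{t_1,t_1'}\big|\mathbb E_{t_2,\dots,t_k}\,e^{i\xi(t_1-t_1')t_2\cdots t_k}\big|^2\Big)^{1/2}.$$
We have $|t_1-t_1'|\ge|\xi|^{-1/2}$ except with probability $O(|\xi|^{-\beta/4})$. So (SP) bounds the second term by $O(|\xi|^{-\beta/8}+|\xi|^{-\tau/2})$. This gives (4) for small $\eta$. ∎

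## 5. Smoothing on nilpotent groups

Fix $\beta$ and $N\ge2$, and let $s_0=s_0(\beta)$. Let $G_s$ be the simply connected group whose Lie algebra is free nilpotent of step $s$ on generators $e_1,\dots,e_N$. Choose a basis of iterated brackets, consistently in $s$, declare it orthonormal, and put $|g|=|\log g|$. Let
$$u(y)=\exp(ye_1+y^2e_2+\dots+y^Ne_N).$$

For $s\ge s_0-1$ and $0<\delta<1$, call $\zeta\in L^1(G_s)$ a *$\delta$-atom* if:

- $\zeta$ is supported in $\{|g|\le\delta\}$ and $\|\zeta\|_1\le1$;
- $\|\zeta(g^{-1}\cdot)-\zeta\|_1\le\delta^{-7}|g|$ for all $g$;
- the pushforward of $\zeta$ to the quotient $G_{s_0-1}$ is zero.

For $s\ge s_0$, the pushforward of a $\delta$-atom to $G_{s-1}$ is a $\delta$-atom.

**Proposition 8.** For each $s\ge s_0-1$ there is $\varepsilon_s\in(0,1]$, depending only on $\beta,N,s$, such that
$$\int|\langle\pi(u(y))\pi(\zeta)v,v'\rangle|\,d\nu(y)\lesssim\delta^{\varepsilon_s}.\tag{6}$$
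Here $\nu$ is any $(\beta,3)$-Frostman probability measure on $[0,1)$, $\zeta$ is any $\delta$-atom, $\pi$ is any continuous unitary representation of $G_s$, and $v,v'$ are unit vectors.

*Proof.* We use induction on $s$. For $s=s_0-1$ we have $\zeta=0$. Let $s\ge s_0$, put $c=\varepsilon_{s-1}/2$, and assume, as we may, that $\delta$ is small.

Estimate (6) is equivalent to the same bound for the operator norms $\|\pi(u_*(a\nu)*\zeta)\|$, for all measurable $a$ with $|a|\le1$. The supremum of such a norm over all unitary representations equals its supremum over irreducible ones. So we may assume $\pi$ is irreducible.

Let $\mathfrak z$ be the span of the brackets of length $s$. It is central, so by Schur's lemma $\pi(\exp Z)=e^{i\ell(Z)}$ for $Z\in\mathfrak z$, where $\ell\in\mathfrak z^*$.

*Case 1: $|\ell|>\delta^{-8}$.* Choose $Z\in\mathfrak z$ with $e^{i\ell(Z)}=-1$ and $|Z|\lesssim\delta^8$. The second property of atoms gives $2\|\pi(\zeta)\|\le\delta^{-7}|Z|\lesssim\delta$.

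*Case 2: $\delta^{-c}\le|\ell|\le\delta^{-8}$.* On $\mathbb R^N=\operatorname{span}(e_j)$, the form
$$\Phi(V_1,\dots,V_s)=\ell([V_1,[V_2,\dots,[V_{s-1},V_s]\dots]])$$
has norm $\Lambda\asymp|\ell|$. Let $\eta$ be given by Lemma 7. Put $Q=\lceil\delta^{-17}\rceil$ and $\eta'=c\eta/20$. For small $\delta$,
$$3Q^{\eta'}\le\Lambda^\eta.\tag{7}$$

Write $\hat y=\lfloor Qy\rfloor/Q$. Replacing $u(y)$ by $u(\hat y)$ in (6) costs $O(\delta^{-7}/Q)=O(\delta^{10})$. Let $\mu$ be the law of $u(\hat y)$ and $S$ its support.

By the Baker–Campbell–Hausdorff formula, the exponential coordinates of a fixed word in elements $u(y_i)^{\pm1}$ are polynomials in the $y_i$, of degree at most $Ns$, with rational coefficients. Therefore $|(S^{-1}S)^n|\le C_nQ^D$ with $D=Ns\dim G_s$.

Let $\varepsilon$ be given by Lemma 5 for $D$, $L=2^s$ and $\eta'$. We show that the integral in (6) is less than $2Q^{-\varepsilon}$. Suppose not. Then Lemma 5 applies to the unit vector $w$ in the direction of $\pi(\zeta)v$, and yields a set $S'$.

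Let $E=\{y:u(\hat y)\in S'\}$. By (7), the normalised restriction of $\nu$ to $E$ is $(\beta,\Lambda^\eta)$-Frostman. Take $y_i,z_i$ from Lemma 7. Writing $(g,g')=gg'g^{-1}g'^{-1}$, put
$$g_i=u(\hat z_i)^{-1}u(\hat y_i),\qquad a=g_1,\qquad b=(g_2,(g_3,\dots,(g_{s-1},g_s)\dots)).$$
Then $ba\in(S'^{-1}S')^L$. The values of $b$ lie in the $(s-1)$st term of the lower central series, which is abelian because $s\ge3$. Also
$$\pi(a)\pi(b)=e^{i\Phi(\hat V_1,\dots,\hat V_s)}\pi(b)\pi(a),\qquad\hat V_i=P(\hat y_i)-P(\hat z_i).$$
Removing the hats changes the phase by $O(\Lambda/Q)=o(\Lambda^{-1})$. So (1), Lemma 6 and (4) give
$$Q^{-\eta'}\le\mathbb E\,|\langle\pi(ba)w,\pi(b'a')w\rangle|^2\le2\Lambda^{-\eta}.$$
This contradicts (7).

*Case 3: $|\ell|<\delta^{-c}$.* We cancel the central character by tensoring. In exponential coordinates, $G_s=G_{s-1}\times\mathfrak z$ with product
$$(x,Z)\cdot(x',Z')=(xx',\,Z+Z'+\Theta(x,x')),$$
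where $\Theta$ is polynomial and $\Theta(1,x')=0$. Define a unitary representation $\pi_0$ on $L^2(G_{s-1})$ by
$$(\pi_0(x,Z)F)(xx')=e^{-i\ell(Z+\Theta(x,x'))}F(x').$$
Fix a unit vector $v_0\in C_c^\infty(G_{s-1})$, independent of $\ell$. For $g$ in a bounded set,
$$\|\pi_0(g)v_0-v_0\|\lesssim\delta^{-c}|g|.\tag{8}$$
The representation $\tilde\pi=\pi\otimes\pi_0$ factors through $G_{s-1}$. By (8),
$$\|\tilde\pi(\zeta)(v\otimes v_0)-\pi(\zeta)v\otimes v_0\|\lesssim\delta^{1-c}.$$

Again by (8), we can split $[0,1)$ into $O(\delta^{-c})$ intervals $I$ such that $|\langle\pi_0(u(y))v_0,v_I\rangle|\ge1/2$ on $I$. Here $v_I=\pi_0(u(y_I))v_0$ for a point $y_I\in I$. On $I$, the integrand of (6) is then at most
$$2\,|\langle\tilde\pi(u(y))\tilde\pi(\zeta)(v\otimes v_0),\,v'\otimes v_I\rangle|+O(\delta^{1-c}).$$
By induction, the integral in (6) is $\lesssim\delta^{-c}\delta^{\varepsilon_{s-1}}+\delta^{1-c}\lesssim\delta^c$. ∎

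## 6. Proof of Theorem 2(a)

### Reductions

By a partition of unity, we may assume that $\psi$ is supported in a small neighbourhood of a point $(x_0,y_0)$ where (H) holds.

Replacing $\gamma_y$ by $\gamma_{y_0}^{-1}\circ\gamma_y$ leaves $X_y$ unchanged, so assume $\gamma_{y_0}=\mathrm{id}$. Cut off $\gamma_y(x)-x$ away from $x_0$. Then, for $y$ near $y_0$, each $\gamma_y$ is a diffeomorphism of $\mathbb R^d$ equal to the identity outside a fixed compact set. After a translation, these $y$ lie in $(0,1)$.

It suffices to find $\varepsilon'>0$ such that, for large $\lambda$,
$$\|T_\nu h\|_2\lesssim\lambda^{-\varepsilon'}\quad\text{whenever }\|h\|_2=1\text{ and }\operatorname{supp}\hat h\subset\{\lambda/2\le|\xi|\le2\lambda\}.\tag{9}$$
Indeed, $T_\nu$ is bounded on every $H^\sigma$. So the Littlewood–Paley projections $\Delta_\lambda$ satisfy $\|\Delta_{\lambda'}T_\nu\Delta_\lambda\|\lesssim_n\min(\lambda/\lambda',\lambda'/\lambda)^n$ for all $n$. Taking the geometric mean with (9) and summing proves the theorem with $\varepsilon=\varepsilon'/2$.

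### Long brackets span

Let $\mathfrak g=\mathfrak g_{y_0}$, let $\mathfrak g^{(k)}$ be the span of the brackets of length at least $k$, and let $\mathfrak h$ be the subalgebra of fields vanishing at $x_0$. By (H), $\mathfrak g=\mathfrak h+\mathfrak g^{(2)}$. Expanding a $k$-fold bracket gives $\mathfrak g^{(k)}\subset\mathfrak h+\mathfrak g^{(k+1)}$. So every $\mathfrak g^{(k)}$ spans $\mathbb R^d$ at $x_0$.

Put $s_0=s_0(\beta/2)$. Give $\partial_y^{j-1}X_y$ weight $j$, and let weights add under brackets. Choose $N_0$ so that

> brackets of length at least $s_0$ and weight at most $N_0$ span $\mathbb R^d$ at $(x_0,y_0)$.

**The exponent $\varepsilon'$ will depend only on $\beta$ and $N_0$.** Set $N=\lceil26N_0/\beta\rceil$ and $G=G_N$.

### Transference

For $y_*$ near $y_0$, let $\varphi_t=\gamma_{y_*}^{-1}\circ\gamma_{y_*+t}$. The chain rule gives
$$\partial_t(h\circ\varphi_t)=X_{y_*+t}(h\circ\varphi_t).\tag{10}$$
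By the Magnus expansion (compare [CNSW]), the Taylor series in $t$ of the operator $h\mapsto h\circ\varphi_t$ is $\exp(\sum_jt^jY_j)$. Here $Y_j$ equals $\partial_y^{j-1}X_{y_*}/j!$ plus a Lie polynomial of weight $j$ in the lower derivatives.

These relations are triangular and preserve weight. So there are brackets $W_1,\dots,W_d$ of the $Y_j$, of lengths at least $s_0$ and weights $w_i\le N_0$, which form a frame uniformly for $(x,y_*)$ near $(x_0,y_0)$.

Let $r>0$ be small. Substitute $r^jY_j$ for $e_j$ in the basis brackets of the Lie algebra of $G$. For $g\in G$, let $F_g$ be the time-one flow of the field obtained from $\log g$, and put $U_gh=h\circ F_g$. By Taylor's theorem in $r$ and the Baker–Campbell–Hausdorff formula,
$$F_{g'}\circ F_g=F_{gg'}+O(r^{N+1}),\qquad\varphi_{rt}=F_{u(t)}+O(r^{N+1}).$$
These hold in the supremum norm, uniformly for $g,g'$ in a bounded set and $t\in[0,1]$.

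If $\|DF-I\|_\infty$ and $\|DF'-I\|_\infty$ are at most $1/2$, then $\|h\circ F-h\circ F'\|_2\lesssim\|F-F'\|_\infty\|\nabla h\|_2$. To see this, integrate along the convex combinations of $F$ and $F'$, which are uniformly bi-Lipschitz. Hence
$$\|U_gU_{g'}h-U_{gg'}h\|_2+\|h\circ\varphi_{rt}-U_{u(t)}h\|_2\lesssim r^{N+1}\|\nabla h\|_2.\tag{11}$$

Let $R$ be the right regular representation of $G$. Suppose $m\in L^1(G)$ is supported in a fixed compact set $K_0$ and $\|m\|_1\le1$. Write $U(m)=\int m(g)U_g\,dg$. Then
$$\|U(m)h\|_2\lesssim\|R(m)\|\,\|h\|_2+r^{N+1}\|\nabla h\|_2.\tag{12}$$
To prove this, let $K_1=\{|g|\le1\}$ and $H_x(g)=h(F_g(x))\mathbf 1_{K_1K_0}(g)$. For $g\in K_1$, (11) shows that $U_gU(m)h(x)$ equals $(R(m)H_x)(g)$ up to an error of $L^2(dx)$ norm $O(r^{N+1}\|\nabla h\|_2)$. Square, integrate over $x$ and $g\in K_1$, and use that $\|U_gh\|_2\asymp\|h\|_2$ for bounded $g$.

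### Proof of (9)

All error terms below are measured in $L^2$. Apply Lemma 4 to $\nu$ with $r_0\asymp\lambda^{-\beta/(13N_0)}$. The discarded mass contributes $O(r_0)$. Each piece lies in an interval $[y_*,y_*+r)$ with
$$r\ge\lambda^{-1/(2N_0)},\qquad r^{N+1}\lesssim\lambda^{-2}.$$
On each piece, replace $\psi(x,y)$ by $\psi(x,y_*)$, at a total cost of $O(r_0)$.

Let $\chi$ be a cutoff supported near $x_0$ and equal to $1$ on a neighbourhood of $\gamma(\operatorname{supp}\psi)$. Put $h_*=(\chi h)\circ\gamma_{y_*}$. The masses of the pieces sum to at most $1$. So by (11) it suffices to bound
$$\mathcal Sh_*,\qquad\mathcal S=\int U_{u(t)}\,d\mu(t),$$
uniformly over $(\beta/2,3)$-Frostman probability measures $\mu$ on $[0,1)$.

Call a function *tame* if its derivatives of order $j\le2$ have $L^2$ norm $O(\lambda^j)$. By its Fourier support, $h$ is $\lambda^{-1}$ times the divergence of a vector field with tame components. Since the $W_i$ form a frame on the support of $\chi\circ\gamma_{y_*}$, the chain and product rules give
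$$h_*=\lambda^{-1}\sum_{i=1}^dW_ih_i+O(\lambda^{-1}),\qquad h_i\text{ tame}.$$

Let $\varepsilon_N$ be the exponent in Proposition 8 for $\beta/2$, and put $\theta=\varepsilon_N/4$. Let $E_i$ be the bracket of the $e_j$ that corresponds to $W_i$, and set
$$g_i=\exp(\lambda^{-1-\theta}r^{-w_i}E_i).$$
Then $|g_i|\lesssim\lambda^{-1/2}$, and $F_{g_i}$ is the flow of $W_i$ for time $\lambda^{-1-\theta}$. Taylor's formula along this flow gives
$$h_*=\lambda^\theta\sum_i(U_{g_i}-1)h_i+O(\lambda^{-\theta}).\tag{13}$$

Let $\zeta_0$ be a fixed smooth compactly supported probability density on $G$, rescaled linearly in exponential coordinates to scale $\lambda^{-3}$. Put $\zeta_i=\frac12(\zeta_0(g_i^{-1}\cdot)-\zeta_0)$. Its $L^1$ Lipschitz constant under left translation is $O(\lambda^3)$, and $g_i$ has trivial image in $G_{s_0-1}$. So for large $\lambda$, $\zeta_i$ is a $\delta$-atom with $\delta\asymp\lambda^{-1/2}$.

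By (11) and tameness,
$$\mathcal S(U_{g_i}-1)h_i=2\,U((u_*\mu)*\zeta_i)\,h_i+O(\lambda^{-1}).$$
Proposition 8 gives $\|R((u_*\mu)*\zeta_i)\|\lesssim\lambda^{-\varepsilon_N/2}=\lambda^{-2\theta}$. Now (12) and (13) give $\|\mathcal Sh_*\|_2\lesssim\lambda^{-\theta}$. This proves (9) with $\varepsilon'=\min\{\theta,\beta/(13N_0)\}$. ∎

## 7. Proof of Theorem 2(b)

Suppose (H) fails at a point where $\psi\ne0$. Normalise the point to be $(0,0)$ and assume $\gamma_0=\mathrm{id}$. We may also assume $\varepsilon\le1$.

Let $\mathfrak g$ and $\mathfrak h$ be as in Section 6, and let $\mathcal U$ be the enveloping algebra of $\mathfrak g$. Choose $Z_1,\dots,Z_n\in\mathfrak g$ whose values at $0$ form a basis of $\{Z(0):Z\in\mathfrak g\}$. Write $Z^\alpha=Z_1^{\alpha_1}\cdots Z_n^{\alpha_n}$. By the Poincaré–Birkhoff–Witt theorem,
$$\mathcal U=\operatorname{span}\{Z^\alpha\}+\mathfrak h\,\mathcal U,\qquad\text{and}\quad(Dh)(0)=0\ \text{ for }D\in\mathfrak h\,\mathcal U.\tag{14}$$

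Let $\mathcal E(t)=e^{t_nZ_n}\circ\dots\circ e^{t_1Z_1}(0)$, a composition of flows. By (10), there are $D_j\in\mathcal U$ such that for every smooth $h$ we have the Taylor expansion
$$h(\gamma_y(\mathcal E(t)))\sim\sum_{\alpha,j}\frac{t^\alpha y^j}{\alpha!}\,(Z^\alpha D_jh)(0).\tag{15}$$
Below, $L$ is a large fixed integer and $\rho\to0$.

*Case $n<d$* (the obstruction of [CNSW]). Choose coordinates $(x',x'')$ in which the image of $\mathcal E$ is $\{x''=0\}$. If $h$ vanishes there, then $(Z^\alpha h)(0)=0$ for all $\alpha$. By (14), the whole series (15) then vanishes. Therefore
$$|\gamma_y(x)''|\lesssim|x''|+(|x|+|y|)^L.$$

Let $\mathcal R=\{|x'|\le\rho,\ |x''|\le\rho^L\}$, let $h$ be the indicator of a large constant dilate of $\mathcal R$, and let $\nu$ be Lebesgue measure on $[0,\rho]$. Then $|T_\nu h|\gtrsim\rho$ on $\mathcal R$. Sobolev embedding gives $\rho|\mathcal R|^{1/p}\lesssim|\mathcal R|^{1/2}$ for some $p=p(\varepsilon,d)>2$. This is false for large $L$.

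*Case $n=d$.* Choose $\xi\ne0$ orthogonal to the values of $[\mathfrak g,\mathfrak g]$ at $0$. Then $\omega(Z)=\xi\cdot Z(0)$ extends to an algebra homomorphism $\mathcal U\to\mathbb R$ that vanishes on $\mathfrak h\,\mathcal U$.

Define $c$ near $0$ by $c(\mathcal E(t))=\sum_it_i\,\omega(Z_i)$, so that $\nabla c(0)=\xi$. By (14), $(De^c)(0)=\omega(D)$ for all $D\in\mathcal U$. Hence for $h=e^c$ the series (15) factors into a series in $t$ times a series in $y$. Taking logarithms,
$$c(\gamma_y(x))=c(x)+c(\gamma_y(0))+O((|x|+|y|)^{L+1}).$$

Put $\lambda=\rho^{-L}$ and
$$h=e^{i\lambda c}\,\mathbf 1_{B(0,C\rho)},\qquad d\nu=e^{-i\lambda c(\gamma_y(0))}\,\mathbf 1_{[0,\rho]}(y)\,dy.$$
The hypothesis extends to this complex measure by linearity. For $|x|\le\rho$,
$$T_\nu h(x)=\rho\,e^{i\lambda c(x)}\big(\psi(0,0)+O(\rho)\big).$$

Let $\phi=e^{i\lambda c}\chi(\cdot/\rho)$, where $\chi\ge0$ is a nonzero bump function on the unit ball. Then $|\langle T_\nu h,\phi\rangle|\gtrsim\rho^{d+1}$. One integration by parts gives $\|\phi\|_{H^{-1}}\lesssim(\lambda\rho)^{-1}\rho^{d/2}$, so by interpolation $\|\phi\|_{H^{-\varepsilon}}\lesssim(\lambda\rho)^{-\varepsilon}\rho^{d/2}$. The assumed bound now gives $\rho\lesssim\rho^{\varepsilon(L-1)}$, which is false for large $L$. ∎

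## 8. Proofs of Theorem 1 and Corollary 3

*Proof of Theorem 1.* Put
$$p=f_y/f_x,\qquad\kappa=\partial_x\partial_y\log|p|.$$
Since $f$ is nonspecial, neither $f_x$ nor $f_y$ vanishes identically. Nor does $\kappa$: otherwise locally $p=b'(y)/a'(x)$, and $f$ is a function of $a(x)+b(y)$. So $F=(f_xf_y)^3\kappa$ extends to a nonzero analytic function on $\Omega$, which vanishes wherever $f_xf_y$ does.

Fix $0<\alpha<\dim A$. Frostman's lemma gives nonzero measures $\mu$ and $\nu$, with compact supports in $A$ and $B$, such that $\mu$ has finite $\alpha$-energy and $\nu$ is $(\beta/2,1)$-Frostman. Their supports have no isolated points. By the identity theorem in each variable, $F(x_0,y_0)\ne0$ at some point of $\operatorname{supp}\mu\times\operatorname{supp}\nu$.

Take $\gamma=f$ near this point. At $y=y_0$, the fields $X=p\,\partial_x$ and $X'=p_y\,\partial_x$ satisfy
$$[X,X']=p^2\kappa\,\partial_x,$$
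so (H) holds. Choose $c$ so that $Z=X'-cX$ vanishes at $x_0$. Since $[Z,X](x_0)\ne0$, the derivative $b$ of the coefficient of $Z$ at $x_0$ is nonzero. Hence
$$((\operatorname{ad}Z)^{s_0-1}X)(x_0)=(-b)^{s_0-1}X(x_0)\ne0.$$
We may therefore take $N_0=2s_0$ in Section 6. So the exponent $\varepsilon$ of Theorem 2(a) depends only on $\beta$.

Choose $\psi\ge0$ supported near $(x_0,y_0)$ and positive at that point. The measure
$$m=f_*(\psi\cdot(\mu\times\nu))=T_\nu^*\mu$$
is nonzero and supported in $f(A\times B)$. Finite $\alpha$-energy means $\mu\in H^{(\alpha-1)/2}$. By Theorem 2(a) and duality, $m\in H^{(\alpha+2\varepsilon-1)/2}$.

If $\alpha+2\varepsilon<1$, then $m$ has finite $(\alpha+2\varepsilon)$-energy. Otherwise $m\in L^2$. Letting $\alpha\uparrow\dim A$ proves both assertions. ∎

*Proof of Corollary 3.* Condition (H) does not depend on coordinates. By Theorem 2(a), a partition of unity and duality, the map $\mu\mapsto\int(\gamma_y)_*\mu\,d\nu(y)$ sends $H^\sigma$ to $H^{\sigma+\varepsilon}$ for every $\sigma$. Every probability measure lies in $H^{-d}$, where $d$ is the dimension of the manifold. Iterate and apply Sobolev embedding. A stationary measure is fixed by this map, so it lies in every $H^\sigma$. ∎
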